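\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\uL}{\underline L}
\newcommand{\K}{\mathsf K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\title[Nonperturbative solutions]{Large Nonperturbative Solutions to Supercritical Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global solutions of arbitrary amplitude, with no symmetry, for the defocusing wave equation in $\R^{3+1}$
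$$u_{tt}-\Delta u+|u|^Nu=0,\qquad 4<N<\infty.$$
The data may be arbitrarily large in every scale-invariant norm, provided that their profile changes slowly from one scale to the next. The class includes smooth compactly supported data whose solutions scatter, yet are far from free waves over arbitrarily many scales.

In particular, all smooth homogeneous data, of any size, generate a unique global self-similar solution. This solution remains the long-time limit after an arbitrary change of the data in a ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
We study real-valued solutions of
\begin{equation}\label{eq}
u_{tt}-\Delta u+|u|^Nu=0,\qquad u(0)=u_0,\quad u_t(0)=u_1,\qquad x\in\R^3,
\end{equation}
for any real $N>4$. Put $\alpha=2/N$. The equation is preserved by the rescaling $u_\lambda(t,x)=\lambda^\alpha u(\lambda t,\lambda x)$, which is generated by
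$$S=t\partial_t+x\cdot\nabla+\alpha.$$
The critical Sobolev exponent is $s_c=3/2-\alpha>1$, so the conserved energy gives no control at small scales.

With $x=r\omega$ and $r=|x|$, any data that are smooth away from the origin can be written as
\begin{equation}\label{data}
u_0=r^{-\alpha}a_0(\log r,\omega),\qquad u_1=r^{-1-\alpha}a_1(\log r,\omega).
\end{equation}
We call $a=(a_0,a_1)(s,\omega)$ the \emph{profile}, and we set
$$\|a\|_*=\|a_0\|_{C^3(\R\times S^2)}+\|a_1\|_{C^2(\R\times S^2)}.$$
Rescaling translates the profile in $s$, so this norm is critical. Small data theory asks for $a$ to be small. We show that it is enough for $\partial_sa$ to be small.

Since \eqref{data} may be singular at the origin, we use the following notion of solution.

\begin{definition}
A distributional solution of \eqref{eq} is \emph{admissible} if it is locally bounded away from the point $(t,x)=(0,0)$, and $(u,u_t)$ is locally bounded in time with values in $(H^1_{loc}\cap L^{N+2}_{loc})\times L^2_{loc}$.
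\end{definition}

\begin{theorem}[Main result]\label{main}
For every $N>4$ there is a constant $C_0$ with the following property. Let $A\ge2$ and let $a$ be a smooth profile such that
\begin{equation}\label{hyp}
\|a\|_*\le A,\qquad \eps:=\|\partial_sa\|_*\le\exp(-A^{C_0}).
\end{equation}
Then \eqref{eq} has an admissible solution for all $t\in\R$, and it is the only admissible solution on any time interval containing $0$. It satisfies
\begin{equation}\label{bounds}
|u|\le\exp(A^{C_0})(|t|+r)^{-\alpha},\qquad |Su|\le\sqrt\eps\,(|t|+r)^{-\alpha}.
\end{equation}
Inside the light cone it obeys a bound that does not involve $A$:
\begin{equation}\label{universal}
|u|\le c_N(t^2-r^2)^{-\alpha/2}+\sqrt\eps\,|t|^{-\alpha},\qquad c_N=\big(\alpha(2-\alpha)\big)^{1/N}.
\end{equation}
If the data are smooth on all of $\R^3$, then $u$ is $C^2$, and $C^\infty$ when $N$ is even. If they also have compact support, then $u\in L^{2N}(\R^{3+1})$ and $u$ scatters in $\dot H^{s_c}\times\dot H^{s_c-1}$ as $t\to\pm\infty$.
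\end{theorem}

Homogeneous data have $\eps=0$, so no restriction at all is placed on them.

\begin{corollary}\label{selfsim}
For any $b_0,b_1\in C^\infty(S^2)$, the data $(r^{-\alpha}b_0(\omega),r^{-1-\alpha}b_1(\omega))$ generate a unique global admissible solution $U_b$. It is self-similar, that is, $(U_b)_\lambda=U_b$ for all $\lambda>0$.
\end{corollary}

Every compactly supported profile also becomes eligible once it is stretched.

\begin{corollary}\label{slow}
Let $a_0,a_1\in C_c^\infty(\R\times S^2)$ be arbitrary. For all sufficiently small $\delta>0$, the $C_c^\infty$ data
\begin{equation}\label{slowdata}
u_0^\delta=r^{-\alpha}a_0(\delta\log r,\omega),\qquad u_1^\delta=r^{-1-\alpha}a_1(\delta\log r,\omega)
\end{equation}
generate a global classical solution $u^\delta$ that scatters in both time directions. All data in an $\dot H^{s_c}\times\dot H^{s_c-1}$ neighborhood of \eqref{slowdata} also give global scattering solutions.

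For each $s\in\R$, the rescaled solution $(u^\delta)_{\exp(s/\delta)}$ converges to $U_{a(s,\cdot)}$ as $\delta\to0$, locally uniformly away from $(0,0)$.
\end{corollary}

Our last result allows arbitrary data in a ball. Such data are not known to give a global classical solution, so we use the Segal--Strauss weak solutions recalled in Proposition \ref{SS}. These agree with the classical solution for as long as it exists.

\begin{theorem}\label{attract}
Let $u_0,u_1\in C^\infty(\R^3)$ coincide outside some ball with the data of $U_b$. Then every Segal--Strauss solution satisfies
$$\lim_{t\to\infty}\big\|t^\alpha u(t,t\,\cdot)-U_b(1,\cdot)\big\|_{L^{N+2}(\R^3)}=0.$$
\end{theorem}

The idea of the proof is that the vector field $t\partial_t+x\cdot\nabla$ is spacelike outside the light cone and timelike inside it. Suppose that $Su$ is small. Outside the cone, $u$ then behaves like a wave in two space dimensions, where every power is energy-subcritical. Inside, it almost solves an elliptic equation with a maximum principle. Together these facts bound $u$. In turn, $Su$ solves the linearized equation, whose potential is large but nonnegative and almost homogeneous. Such a potential cannot amplify a wave as fast as the supercritical scaling damps it, so $Su$ stays small.

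\begin{remark}
We do not settle the problem for general large data, even radial ones. In particular, the conjecture in \cite{BeSo} that all defocusing solutions disperse is proved here only for the data described above. The defocusing sign is used throughout.
\end{remark}

\subsection{Large solutions}
Beceanu and Soffer \cite{BeSo} discuss what it should mean for a global solution to be large, and they show that several natural candidates are small in a well-chosen critical norm. The solutions of Corollary \ref{slow} pass two stronger tests.

First, no critical norm of the data is small. Consider any scale-invariant norm on a space that embeds continuously in the distributions. For a fixed test function $\varphi$ we have $|\langle(u_0)_\lambda,\varphi\rangle|\le C_\varphi\|u_0\|$ for all $\lambda$. Taking $\lambda=e^{s/\delta}$ gives
$$\liminf_{\delta\to0}\|u_0^\delta\|\ge C_\varphi^{-1}\Big|\int r^{-\alpha}a_0(s,\omega)\varphi\,dx\Big|,$$
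and the right side is at our disposal. For comparison, the main example of \cite{BeSo} is a shell of thickness $h\ll1$ and height $Lh^{-2/(3N)}$. Its norm in $\dot B^{-\alpha}_{\infty,\infty}$ is $O(Lh^{4/(3N)})$.

Second, the evolution is not close to the free one. Let $a_0=A$ and $a_1=0$ for $|s|\le1$. By Kirchhoff's formula, the free wave with data \eqref{slowdata} equals $(1-\alpha)At^{-\alpha}$ at $x=0$ for $e^{-1/\delta}\le t\le e^{1/\delta}$. By \eqref{universal}, $|u^\delta(t,0)|\le(c_N+1)t^{-\alpha}$. So the nonlinearity cancels all but a fraction $O(1/A)$ of the free wave, over about $1/\delta$ dyadic scales.

\subsection{History of the problem}
Solutions of \eqref{eq} that stay bounded in the critical Sobolev space scatter. This was proved by Kenig--Merle \cite{KeMe} for radial data, and by Killip--Visan \cite{KiVi} for general data and even $N$. Without such a bound, defocusing equations can blow up. Tao \cite{Tao} showed this for systems in three dimensions. For the power nonlinearity in higher dimensions see Shao--Wei--Zhang \cite{SWZ1}, Buckmaster--Chen \cite{BuCh}, and Cadiot--Ionescu--Palasek \cite{CIP}; see also \cite{SWZ2} on the real-valued equation.

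Large global solutions were constructed by Krieger--Schlag \cite{KrSc}, Beceanu--Soffer \cite{BeSo}, and Luk--Oh--Yang \cite{LOY}, all in radial symmetry. Recently Dong--Wyatt--Zhao \cite{DWZ} treated a class of data that are large in every homogeneous Sobolev norm. The closest work to ours is \cite{KrSc}, where a radial self-similar solution that is large outside the light cone is glued to one that is small inside it.

For small homogeneous data, self-similar solutions were obtained by Pecher \cite{Pec}, Planchon \cite{Pla}, and Ribaud--Youssfi \cite{RiYo}. Radial profiles were studied by Kavian--Weissler \cite{KaWe}. We know of no earlier result for nonradial homogeneous data of arbitrary size.

Two results on the Navier--Stokes equations served as models. Jia--\v Sver\'ak \cite{JiSv} constructed self-similar solutions for large homogeneous data. Chemin--Gallagher \cite{ChGa} constructed large global solutions that vary slowly in one space direction; here that direction is replaced by the scale. Our tools are classical: Morawetz's dilation multiplier, Klainerman's vector fields, a barrier of Keller--Osserman type, and a relative energy in the spirit of Struwe \cite{Str}.

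Section \ref{linear} contains the linear estimates, Section \ref{standard} recalls standard facts, and Section \ref{proofs} proves the results above.

\section{Notations}
Constants $C$, and those implied by $\les$, depend only on $N$ and on the exponent $\theta$ below. We write $\K$ for any quantity of the form $\exp(A^C)$; it may change from line to line. Let
$$\sigma=\tfrac12-\alpha=s_c-1>0,\qquad f(u)=|u|^Nu,\qquad F(u)=\frac{|u|^{N+2}}{N+2}.$$
Note that $f\in C^5$. We use the operators
$$\Box=\partial_t^2-\Delta,\qquad X=t\partial_t+x\cdot\nabla,\qquad L=\partial_t+\partial_r,\qquad\uL=\partial_t-\partial_r.$$
The letter $\Omega$ stands for any rotation field $x_i\partial_j-x_j\partial_i$. The letter $Z$ stands for a rotation, a boost $t\partial_i+x_i\partial_t$, or $S$, and $Z^I$ is a product of $|I|$ of these. By time reversal we work with $t\ge0$.

Let $B_R=\{|x|\le R\}$ and $e[w]=|\nabla_{t,x}w|^2+r^{-2}w^2$. For functions on $[0,T)\times\R^3$ and $0<\theta<1/2$, define
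\begin{align*}
\|w\|_\theta^2&=\sup_{0\le t<T}\ \sup_{R>t}R^{-2\theta}\int_{B_R}e[w](t)\,dx,\\
(\|g\|_\theta')^2&=\sup_{0\le t<T}\ \sup_{R>t}R^{-2\theta}\int_{B_R}(t+r)^2g(t)^2\,dx.
\end{align*}
We denote by $[w]_\theta$ the first norm restricted to $t=0$. These norms are critical when $\theta=\sigma$.

Given $w$, we always write $\psi=rw$ and $q=r^{-2}|\nabla_\omega\psi|^2$. Thus
$$r\,\Box w=\psi_{tt}-\psi_{rr}-r^{-2}\Delta_\omega\psi,\qquad r^2e[w]\sim\psi_t^2+\psi_r^2+q+r^{-2}\psi^2.$$

\section{Estimates for the linearized flow}\label{linear}

We begin with a form of the Klainerman--Sobolev inequality.

\begin{lemma}\label{sob}
For $0\le t<T$,
\begin{align}
|w(t,x)|^2&\les r^{-1}\sum_{j\le1}\int_{r\le|y|\le2r}e[\Omega^jw](t,y)\,dy,\label{sob0}\\
|w(t,x)|&\les(t+r)^{\theta-1/2}\sum_{|I|\le1}\|Z^Iw\|_\theta,\label{sob1}\\
|\nabla_{t,x}w(t,x)|&\les(t+r)^{\theta-1}|t-r|^{-1/2}\sum_{|I|\le2}\|Z^Iw\|_\theta.\label{sob2}
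\end{align}
\end{lemma}

\begin{proof}
On $[1,2]\times S^2$ we have
\begin{equation}\label{cyl}
\|h\|_{L^\infty}\les\|h\|_{H^1}+\sum_\Omega\|\Omega h\|_{H^1}.
\end{equation}
Indeed, the traces of $h$ and $\Omega h$ on each sphere lie in $H^{1/2}(S^2)\subset L^4(S^2)$, and $W^{1,4}(S^2)\subset L^\infty$. Rescaling gives \eqref{sob0}.

For the other two bounds, rescale so that $t+r=1$. Recall that $[Z,\partial_\mu]$ is a constant combination of translations. Recall also that $(t^2-r^2)\partial_\mu$ is a combination of $X$, rotations and boosts, with coefficients linear in $(t,x)$.

Suppose $r\le1/4$. On $B_{1/2}$ all derivatives are then smooth combinations of the $Z$ and the identity, so both bounds follow from $H^2(B_{1/2})\subset L^\infty$.

Suppose $r\ge1/4$. Then \eqref{sob1} follows from \eqref{sob0}. For \eqref{sob2}, let $d=|t-r|$ and apply \eqref{cyl} to $h=\partial_\mu w$ on the shell $r\le|y|\le r+d/8$, stretched to unit thickness. The stretching costs a factor $d^{-1/2}$ and replaces $\partial_r$ by $d\,\partial_r$. On this shell $d\,\partial_r$ is a bounded combination of the $Z$ and the identity.
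\end{proof}

In the rest of this section, $w\in C^j([0,T);H^{2-j})$ for $j=0,1,2$. We assume that $w$ has compact support in $x$ on bounded time intervals and vanishes near $(0,0)$. For a $C^1$ potential $V$, put
$$g=(\Box+V)w,\qquad \mathcal N=[w]_\theta+\|g\|'_\theta.$$

Outside the light cone, neither the sign nor the size of the potential matters.

\begin{lemma}\label{ext}
Let $B_1\ge1$ and assume that
\begin{equation}\label{V1}
\|V(t,r\,\cdot)\|_{L^4(S^2)}\le B_1r^{-2}\qquad\text{for }r\ge t.
\end{equation}
Then, for $0\le t<T$ and $R\ge t$,
$$\int_{t\le|x|\le R}e[w](t)\,dx+\int_0^t\!\!\int_{S^2}(L\psi)^2(t',t'\omega)\,d\omega\,dt'\les e^{CB_1^2}R^{2\theta}\mathcal N^2.$$
\end{lemma}

\begin{proof}
All expressions below are integrated over $S^2$. Let $K\ge2$ and set
$$W=r^{-\theta}e^{-Kt/r},\qquad c=Kt/r-\theta,\qquad \eta=\tfrac12(\psi_t^2+\psi_r^2+q).$$
Then $W_t=-KW/r$ and $W_r=cW/r$. Multiplying the equation by $W\psi_t$ gives
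\begin{multline}\label{extid}
\partial_t(W\eta)-\partial_r(W\psi_t\psi_r)+\frac Wr\Big\{\frac{K+c}4(L\psi)^2+\frac{K-c}4(\uL\psi)^2+\frac K2q\Big\}\\
=W\psi_t(rg-V\psi).
\end{multline}
For $0\le t\le r$ we have $K+c\ge K/2$ and $K-c\ge\theta$. By \eqref{V1} and $H^1(S^2)\subset L^4(S^2)$, the right side of \eqref{extid} is at most
$$\frac Wr\Big\{\frac\theta8\big((L\psi)^2+(\uL\psi)^2\big)+CB_1^2(r^{-2}\psi^2+q)+Cr^4g^2\Big\}.$$
Since $LW\le0$, we also have the Hardy-type inequality
\begin{equation}\label{hardy}
L(Wr^{-2}\psi^2)+\frac Wr\,r^{-2}\psi^2\le\frac Wr(L\psi)^2.
\end{equation}
Add $K/16$ times \eqref{hardy} to \eqref{extid}, and take $K$ to be a large multiple of $B_1^2$. All the bulk terms in $\psi$ are then absorbed, and we obtain
$$\partial_t(W\eta)-\partial_r(W\psi_t\psi_r)+\frac K{16}L(Wr^{-2}\psi^2)\le Cr^{3-\theta}g^2.$$

Integrate this over the region $\{0\le t'\le t,\ t'\le r\le2R-t'\}$, where $e^{-K}\le r^\theta W\le1$. The flux through the outer side is nonnegative. The flux through $r=t'$ is $\frac12W((L\psi)^2+q)$. The top contributes $W(\eta+\frac K{16}r^{-2}\psi^2)$. Summing over dyadic values of $r$, the data contribute $O(KR^\theta[w]_\theta^2)$ and the source contributes $O(R^\theta(\|g\|'_\theta)^2)$. Since $r^{-\theta}\ge(2R)^{-\theta}$ in the region, the lemma follows.
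\end{proof}

Inside the cone we use the dilation energy
$$D[w](t)=\int_0^t\!\!\int_{S^2}\Big\{\frac{t+r}4(L\psi)^2+\frac{t-r}4(\uL\psi)^2+\frac t2q\Big\}\,d\omega\,dr.$$

\begin{lemma}\label{dil}
We have
\begin{gather}
D[w]'(t)=t\int_{S^2}(L\psi)^2(t,t\omega)\,d\omega+\int_{B_t}\Box w\,(X+1)w\,dx,\label{dilid}\\
\int_{B_t}w^2\,dx\le2tD[w],\qquad\int_{B_t}|(X+1)w|^2\,dx\le4tD[w].\label{coerc}
\end{gather}
\end{lemma}

\begin{proof}
Note that $r(X+1)w=X\psi$. After integration over $S^2$,
$$r\,\Box w\,X\psi=\partial_t\Big[\frac t2(\psi_t^2+\psi_r^2+q)+r\psi_t\psi_r\Big]-\partial_r\Big[\frac r2(\psi_t^2+\psi_r^2-q)+t\psi_t\psi_r\Big].$$
The first bracket is the density of $D[w]$. The second vanishes at $r=0$, and at $r=t$ the two brackets add up to $t(L\psi)^2$. This proves \eqref{dilid}.

Since $\psi=0$ at $r=0$, the Cauchy--Schwarz inequality gives
$$\int_{S^2}\psi(t,r\omega)^2d\omega\le\log\frac t{t-r}\int_0^t\!\!\int_{S^2}(t-r')\psi_r^2\,d\omega\,dr'\le2D[w]\log\frac t{t-r}.$$
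Integrating over $0<r<t$ gives the first bound in \eqref{coerc}. The second follows from $2X\psi=(t+r)L\psi+(t-r)\uL\psi$.
\end{proof}

We shall also use the identity
\begin{equation}\label{Xh}
\int_{B_t}Xh\,dx=\frac d{dt}\Big(t\int_{B_t}h\,dx\Big)-4\int_{B_t}h\,dx.
\end{equation}

\begin{proposition}\label{lin}
Assume \eqref{V1}, and assume that for some $B_2\ge1$
\begin{equation}\label{V2}
0\le V\le B_2(t+r)^{-2}\ \text{ everywhere},\qquad(X+2)V\le\tfrac12t^{-2}\ \text{ for }r\le t.
\end{equation}
Then $\|w\|_\theta\les B_2e^{CB_1^2}\mathcal N$.
\end{proposition}

\begin{proof}
Write $\mathcal N_1=e^{CB_1^2}\mathcal N$. A dyadic decomposition gives $\|g(t)\|_{L^2}\les t^{\theta-1}\mathcal N$. Let
$$D_V=D[w]+\frac t2\int_{B_t}Vw^2\,dx\ge D[w],\qquad\Phi(t)=\int_{S^2}(L\psi)^2(t,t\omega)\,d\omega.$$
By \eqref{dilid} and \eqref{Xh},
$$D_V'=t\Phi+\int_{B_t}g\,(X+1)w\,dx+\frac12\int_{B_t}\big((X+2)V\big)w^2\,dx.$$
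By \eqref{coerc} and \eqref{V2}, the last term is at most $D_V/(2t)$. The middle term is at most $D_V/(2t)+2t^2\|g\|_{L^2}^2$. Hence
$$(D_V/t)'\le\Phi+2t\|g\|_{L^2}^2.$$
Since $D_V$ vanishes for small $t$, Lemma \ref{ext} gives $D_V\les t^{1+2\theta}\mathcal N_1^2$.

Now \eqref{coerc} inside the cone and Lemma \ref{ext} outside it show that
\begin{equation}\label{L2}
\|w(t)\|_{L^2(B_R)}\les R^{1+\theta}\mathcal N_1\qquad(R\ge t).
\end{equation}
Summing dyadically, we get $\|Vw(t)\|_{L^2}\les B_2t^{\theta-1}\mathcal N_1$. So $\Box w=g-Vw$ obeys the same bound, which is integrable at $t=0$ because $\theta>0$. For $R\ge t$, the local energy inequality gives
\begin{align*}
\|\nabla_{t,x}w(t)\|_{L^2(B_R)}&\le\|\nabla_{t,x}w(0)\|_{L^2(B_{2R})}+\int_0^t\|\Box w\|_{L^2}\,dt'\\
&\les B_2R^\theta\mathcal N_1.
\end{align*}
The remaining term $\|w/r\|_{L^2(B_R)}$ is controlled by Hardy's inequality and \eqref{L2}.
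\end{proof}

Finally, if $|u|\le B(t+r)^{-\alpha}$, then for $j=2,3$
\begin{equation}\label{prod}
\|f^{(j)}(u)w_1\cdots w_j\|'_\theta\les B^{N+1-j}\|w_1\|_\theta\prod_{i=2}^j\|w_i\|_\sigma.
\end{equation}
To see this, restrict to $R/2\le t+r\le R$ and rescale to $R=1$. Then use H\"older's inequality and $H^1\subset L^6$, and sum over dyadic $R$.

\section{Standard existence results}\label{standard}

We quote the following facts. For the first two see, e.g., \cite{Sog}, and for the third see \cite[Section 2]{KeMe}.

\begin{proposition}\label{local}
\begin{enumerate}
\item[(i)] For $C_c^\infty$ data, \eqref{eq} has a unique maximal solution with $u\in C^j([0,T_+);H^{5-j})$ for $0\le j\le5$. It propagates at speed at most one. If $T_+<\infty$, then $u$ is unbounded.
\item[(ii)] A locally bounded solution with smooth data is $C^2$, and is $C^\infty$ if $N$ is even.
\item[(iii)] If a global solution with $C_c^\infty$ data lies in $L^{2N}(\R^{3+1})$, then it scatters in $\dot H^{s_c}\times\dot H^{s_c-1}$. All data sufficiently close to its data in that space give global scattering solutions.
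\end{enumerate}
\end{proposition}

For $k\ge1$ let $f_k(u)=f(u)$ if $|u|\le k$, and $f_k(u)=k^{N-2}u^3$ otherwise. Its primitive $F_k$, with $F_k(0)=0$, is convex and satisfies
\begin{equation}\label{Fk}
4F_k(u)\le uf_k(u)\le(N+2)F_k(u).
\end{equation}

\begin{proposition}[\cite{Jor}, \cite{Seg}, \cite{Sts}]\label{SS}
For smooth data, the equation $\Box u^k+f_k(u^k)=0$ has a unique global locally bounded solution of locally finite energy. Along a subsequence, $u^k$ converges in $C_{loc}(\R;L^2_{loc})$ to a distributional solution of \eqref{eq}.
\end{proposition}

We call any such limit a \emph{Segal--Strauss solution}.

\section{Proof of the main results}\label{proofs}

The core of the argument is the following a priori estimate.

\begin{proposition}\label{apriori}
There is a constant $C_1$ with the following property. Let $a\in C_c^\infty(\R\times S^2)$ and $A\ge2$ satisfy $\|a\|_*\le A$ and $\eps=\|\partial_sa\|_*\le\exp(-A^{C_1})$. Then the solution is global, and
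\begin{equation}\label{ap}
\sum_{|I|\le2}\|Z^Iu\|_\sigma\le\K,\qquad\sum_{|I|\le2}\|Z^ISu\|_\sigma\le\K\eps.
\end{equation}
The potentials $f'(u)$ and $|u|^N$ satisfy \eqref{V1} and \eqref{V2} with $B_1\le A^C$ and $B_2\le\K$. Moreover,
\begin{equation}\label{ap2}
|u|\le c_N(t^2-r^2)^{-\alpha/2}+\K\eps\,t^{-\alpha}\qquad\text{for }r<t.
\end{equation}
\end{proposition}

\begin{proof}
The fields $Z$ generate symmetries of \eqref{eq}. Put $P=\Box+f'(u)$. Differentiating the equation gives
\begin{equation}\label{comm}
\begin{aligned}
PZ_1u&=0,\\
PZ_1Z_2u&=-f''(u)Z_1u\,Z_2u,\\
PZ_1Z_2Z_3u&=-f''(u)\big(Z_1Z_2u\,Z_3u+Z_1Z_3u\,Z_2u+Z_2Z_3u\,Z_1u\big)\\
&\quad-f'''(u)Z_1u\,Z_2u\,Z_3u.
\end{aligned}
\end{equation}
For $Z=S$ this uses $\Box S=(S+2)\Box$, the homogeneity of $f$, and $\alpha N=2$. In the same way,
\begin{equation}\label{XV}
(X+2)f'(u)=f''(u)Su.
\end{equation}

The Cauchy data of $Su$ have profile $\partial_sa$. Express the higher time derivatives at $t=0$ through the equations for $u$ and $Su$. For $j\le3$ this gives
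$$|\nabla_{t,x}^ju|\le A^Cr^{-\alpha-j},\qquad|\nabla^j_{t,x}Su|\le A^C\eps\,r^{-\alpha-j}\qquad\text{at }t=0.$$
Therefore
\begin{equation}\label{init}
[Z^Iu]_\sigma\le A^C,\qquad[Z^ISu]_\sigma\le A^C\eps\qquad(|I|\le2).
\end{equation}

For $T<T_+$ let $\cS=\cS(T)=\sum_{|I|\le2}\|Z^ISu\|_\sigma$. Since $u$ vanishes near $(0,0)$, this is a finite continuous function of $T$. We assume that $\cS\le\delta_0$, where $\delta_0\le1$ is fixed in Step 4. No constant below depends on $T$, $\delta_0$ or $\eps$. By Lemma \ref{sob},
\begin{equation}\label{Spt}
|Su|+|ZSu|\les\cS(t+r)^{-\alpha},\qquad|\nabla Su|\les\cS(t+r)^{\sigma-1}|t-r|^{-1/2}.
\end{equation}

\emph{Step 1: energy on spheres outside the cone.}
Fix $t<T$ and $r\ge t$, and let $c=t/r\le1$. Apply conservation of energy in the region
$$\{(t',x):0\le t'\le c|x|,\ t'+|x|\le t+r\},$$
which lies below time $t$. The flux density through the surface $t'=c|x|$ is at least $\frac12|x|^{-2}|\nabla_\omega u|^2+F(u)$. The flux through the outer cone is nonnegative. Hence
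$$\int_0^r\!\!\int_{S^2}\big(|\nabla_\omega u|^2+\rho^2|u|^{N+2}\big)(c\rho,\rho\omega)\,d\omega\,d\rho\les A^{N+2}r^{2\sigma}.$$
Set $U(\rho,\omega)=\rho^\alpha u(c\rho,\rho\omega)$. As $2\sigma-1=-2\alpha$, there is $\rho\in[r/2,r]$ with $\|U(\rho)\|_{H^1(S^2)}\le A^C$.

Now $\rho\,\partial_\rho U=\rho^\alpha Su$, and this is bounded in $C^1(S^2)$ by \eqref{Spt}. So the same bound holds at $\rho=r$:
$$\|u(t,r\,\cdot)\|_{H^1(S^2)}\le A^Cr^{-\alpha}.$$
Since $H^1(S^2)\subset L^{4N}(S^2)$, both $f'(u)$ and $|u|^N$ satisfy \eqref{V1} with $B_1\le A^C$.

\emph{Step 2: pointwise bound outside the cone.}
Apply Lemma \ref{ext} with $\theta=\sigma$ to $u$, with $V=|u|^N$, and to $\Omega u$, with $V=f'(u)$. In both cases $g=0$. By \eqref{init} and \eqref{sob0},
\begin{equation}\label{outside}
|u|\le\K r^{-\alpha}\qquad\text{for }r\ge t.
\end{equation}

\emph{Step 3: pointwise bound inside the cone.}
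By rescaling we may work at time $t=1$. Substitute $t\partial_t=S-\alpha-r\partial_r$ in $t^2u_{tt}=t\partial_t(t\partial_t-1)u$. In the unit ball, \eqref{eq} becomes
$$\cL u+f(u)=G,$$
where
\begin{align*}
\cL&=-(\delta_{ij}-x_ix_j)\partial_i\partial_j+2(\alpha+1)x\cdot\nabla+\alpha(\alpha+1),\\
G&=(2r\partial_r+2\alpha+1)Su-S^2u.
\end{align*}
By \eqref{Spt}, $|G|\le C\cS(1-r^2)^{-1/2}$.

A direct computation gives, for $h_\mu=(1-r^2)^\mu$,
$$\cL h_\mu=\mu h_{\mu-1}\big[6(1-r^2)+4(1-\mu-\alpha)r^2\big]+\alpha(\alpha+1)h_\mu.$$
In particular,
$$\cL h_{1/2}\ge2\sigma h_{-1/2},\qquad\cL(c_Nh_{-\alpha/2})+f(c_Nh_{-\alpha/2})=0.$$
Let $\kappa=C\cS/(2\sigma)$. Since $f$ is increasing, each of the two functions
$$\bar u=\max_{|x|=1}|u(1,x)|+\kappa h_{1/2},\qquad\bar u=c_Nh_{-\alpha/2}+\kappa h_{1/2}$$
satisfies $\cL\bar u+f(\bar u)\ge|G|$. In both cases $\limsup_{r\to1}(|u|-\bar u)\le0$.

Suppose that $u-\bar u$ had a positive maximum in the open ball. There the matrix $(\delta_{ij}-x_ix_j)$ is positive, so $\cL(u-\bar u)>0$ and $f(u)>f(\bar u)$. This contradicts $\cL u+f(u)=G$. The same argument applies to $-u$, so $|u|\le\bar u$.

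The first barrier and \eqref{outside} give
\begin{equation}\label{sup}
|u|\le B(t+r)^{-\alpha}\ \text{ on }[0,T)\times\R^3,\qquad B=\K.
\end{equation}
The second barrier gives
\begin{equation}\label{ko}
|u|\le c_N(t^2-r^2)^{-\alpha/2}+C\cS t^{-\alpha}\qquad\text{for }r<t.
\end{equation}

\emph{Step 4: closing the estimate.}
By \eqref{XV}, \eqref{Spt} and \eqref{sup},
$$|(X+2)f'(u)|\le CB^{N-1}\delta_0(t+r)^{-2}.$$
Fix $\delta_0=1/\K$ so that $CB^{N-1}\delta_0\le1/2$. Then Proposition \ref{lin} applies to $V=f'(u)$ and to $V=|u|^N$, with a constant $\K$.

Apply it with $\theta=\sigma$ first to $u$, then to $Zu$, then to $Z_1Z_2u$. By \eqref{comm} and \eqref{prod}, each source term is bounded by norms that have already been estimated. This gives the first bound in \eqref{ap}.

Next apply it to $Su$, then to $ZSu$, then to $Z_1Z_2Su$. Each source term in \eqref{comm} contains a factor $Z^JSu$ of lower order, and its other factors have order at most two. With \eqref{init} we obtain $\cS\le\K\eps$.

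If $C_1$ is large, then $\K\eps\le\delta_0/2$. Also $\cS(T)<\delta_0$ for small $T$, by \eqref{init}. By continuity, $\cS\le\K\eps$ on the whole interval of existence. Since $u$ vanishes near $(0,0)$, \eqref{sup} shows that $u$ is bounded. Hence $T_+=\infty$. Finally, \eqref{ap2} follows from \eqref{ko}.
\end{proof}

The next lemma compares a nearly self-similar solution with an arbitrary one. Their difference need not be small.

\begin{lemma}\label{rel}
Let $u,v$ be locally bounded solutions of locally finite energy on a time interval contained in $(0,\infty)$. Suppose that $w=u-v$ vanishes for $r>t$, and that
$$|v|\le Bt^{-\alpha},\qquad|Sv|\le\eta t^{-\alpha},\qquad B\ge1.$$
Put $\cF(v,w)=F(v+w)-F(v)-f(v)w$ and $\cD=D[w]+t\int\cF\,dx$. Then
\begin{equation}\label{relineq}
\cD'\le\big(1-\alpha+C\eta B^{N-1}\big)\,\cD/t.
\end{equation}
Suppose instead that $u$ solves $\Box u+f_k(u)=0$, that $|v|+|Xv|\le m$, and that $k\ge k_0(m)$. Define $\cF$ with $F_k$ in place of $F$. Then \eqref{relineq} holds with $C_m/k$ added inside the parentheses.
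\end{lemma}

\begin{proof}
We have $\Box w=-\partial_w\cF\in L^2_{loc}$, and $w$ is supported in the cone. So \eqref{dilid} holds, by mollification, with no boundary term. Together with \eqref{Xh} it gives
\begin{equation}\label{relid}
\cD'=\int\big(4\cF-w\,\partial_w\cF+Xv\,\partial_v\cF\big)\,dx.
\end{equation}
Use $Xv=Sv-\alpha v$ and Euler's relation $v\partial_v\cF+w\partial_w\cF=(N+2)\cF$. The integrand becomes
$$(1-\alpha)(2\cF-w\,\partial_w\cF)+Sv\,\partial_v\cF.$$
By convexity, $w\partial_w\cF\ge\cF$, so the first term is at most $(1-\alpha)\cF$.

Moreover $|\partial_v\cF|\les|v|^{N-1}w^2+|w|^{N+1}$ and $\cF\gtrsim|w|^{N+2}$. Hence
$$|Sv\,\partial_v\cF|\les\eta B^{N-1}t^{-2}w^2+\eta\,\cF.$$
Now \eqref{relineq} follows from \eqref{coerc}, whose proof applies to $w$.

For the truncated equation, \eqref{relid} still holds, and nothing changes where $|u|\le k$. Where $|u|>k$, the integrand equals $4F_k(u)-uf_k(u)+O_m(|f_k(u)|)$. By \eqref{Fk} this is at most $C_mF_k(u)/k$. On this set $F_k(u)\le2\cF$ when $k$ is large.
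\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ near $0$, and let $a^n=\chi(s/n)a$. Then
$$\|a^n\|_*\les A,\qquad\|\partial_sa^n\|_*\les\eps+A/n.$$
If $C_0$ and $n$ are large, Proposition \ref{apriori} provides global solutions $u^n$. By \eqref{ap} and Lemma \ref{sob}, their local energies are uniformly bounded, and
\begin{equation}\label{unif}
|u^n|\le\K(t+r)^{-\alpha},\qquad|\nabla_{t,x}u^n|\le\K(t+r)^{\sigma-1}|t-r|^{-1/2}.
\end{equation}
So they are uniformly H\"older continuous on compact sets that avoid $(0,0)$.

A subsequence therefore converges, locally uniformly away from $(0,0)$, to an admissible solution $u$. This solution satisfies \eqref{unif}, \eqref{ap2}, and $|Su|\le\K\eps(t+r)^{-\alpha}$. Here $\K$ does not depend on $C_0$. Taking $C_0$ large gives \eqref{bounds} and \eqref{universal}.

\emph{Uniqueness.} Let $\tilde u$ be another admissible solution. The backward light cone of a point with $r>t$ stays away from $(0,0)$, so both solutions are bounded in it. The local energy inequality then gives $\tilde u=u$ for $r>t$.

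Apply Lemma \ref{rel} with $v=u$, $B=\K$ and $\eta=\K\eps$. For $C_0$ large we get $\cD'\le(1-\alpha/2)\cD/t$. Admissibility implies $\cD(t_0)=O(t_0)$ as $t_0\to0$. Thus
$$\cD(t)\le(t/t_0)^{1-\alpha/2}\,\cD(t_0)\to0\qquad\text{as }t_0\to0,$$
and so $\tilde u=u$.

\emph{Regularity.} Suppose the data are smooth on $\R^3$. By \eqref{hyp} they are bounded in $C^3\times C^2$. By local theory and finite speed of propagation, there is a bounded solution for a short time. It is admissible, so it equals $u$. Hence $u$ is locally bounded everywhere, and Proposition \ref{local}(ii) applies.

\emph{Scattering.} Suppose in addition that the data are supported in $B_{R_0}$. Take $\theta=\sigma/2$. Then $[Z^Iu^n]_\theta\le A^CR_0^{\sigma/2}$ for $|I|\le1$. Apply Proposition \ref{lin} with this exponent to $u^n$ and $Zu^n$, which solve linear equations with $g=0$. By \eqref{sob1}, and after passing to the limit,
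$$|u|\le\K R_0^{\sigma/2}(|t|+r)^{-\alpha-\sigma/2}.$$
Since $2N\alpha=4$ and $u$ is bounded near $(0,0)$, we get $u\in L^{2N}(\R^{3+1})$. Proposition \ref{local}(iii) completes the proof.
\end{proof}

\begin{remark}\label{cont}
The same compactness argument gives continuous dependence. Suppose that profiles $a^n$ and $a$ satisfy \eqref{hyp} with the same $A$, and that $a^n\to a$ locally uniformly. By \eqref{unif} and uniqueness, the corresponding solutions converge locally uniformly away from $(0,0)$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{selfsim}]
Here $\eps=0$, so Theorem \ref{main} applies. For each $\lambda$, the function $(U_b)_\lambda$ is an admissible solution with the same data. Hence it equals $U_b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slow}]
The profile $a(\delta s,\omega)$ is bounded in $\|\cdot\|_*$ uniformly for $\delta\le1$, and its $s$ derivative is $O(\delta)$. So Theorem \ref{main} applies for small $\delta$. Proposition \ref{local}(iii) gives the statement about nearby data.

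The solution $(u^\delta)_{\exp(s_0/\delta)}$ has profile $a(s_0+\delta s,\omega)$, which converges locally uniformly to $a(s_0,\omega)$. We conclude by Remark \ref{cont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attract}]
Let $\zeta$ be smooth, with $\zeta(s)=0$ for $s\le-1$ and $\zeta(s)=1$ for $s\ge0$. Consider the profile $\zeta(\delta s)b(\omega)$. It satisfies \eqref{hyp} with $A$ independent of $\delta$ and with $\eps=O(\delta)$. Let $v$ be the corresponding solution, for a small $\delta$ to be fixed below.

The data of $v$ vanish near the origin, and $v=U_b$ for $r\ge t+1$. By Remark \ref{cont},
\begin{equation}\label{vconv}
t^\alpha v(t,t\,\cdot)-U_b(1,\cdot)\to0\qquad\text{as }t\to\infty,
\end{equation}
uniformly and with supports in a fixed ball.

We first show that $v_t$ decays faster than $t^{-\alpha}$. Let $v^n$ be the approximations from the proof of Theorem \ref{main}, and put $P=\Box+f'(v^n)$. Then
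$$Pv^n_t=0,\qquad PZv^n_t=-f''(v^n)\,v^n_t\,Zv^n.$$
The data of $v^n_t$ and $Zv^n_t$ vanish on a fixed ball, and their energy densities are $O(r^{-4-2\alpha})$. So their norms $[\,\cdot\,]_{\sigma/2}$ are bounded uniformly in $n$. Proposition \ref{lin} with $\theta=\sigma/2$, together with \eqref{prod} and \eqref{sob1}, gives
\begin{equation}\label{vt}
|v_t|\le C_\delta(1+t+r)^{-\alpha-\sigma/2}.
\end{equation}

Choose $R_0\ge1$ so that the data of $u$ and $v$ agree outside $B_{R_0}$, and let $\tau=t+R_0$. Let $u^k$ be as in Proposition \ref{SS}. For large $k$ the bounded function $v$ also solves the truncated equation. Hence $u^k=v$ for $r>\tau$.

We apply Lemma \ref{rel} in the time variable $\tau$, so that $S$ is replaced by $S+R_0\partial_t$. By \eqref{bounds} and \eqref{vt}, its hypotheses hold for all $t\ge0$ with some finite $B$, $\eta$ and $m$. For large $t$ they hold with $B=\K$ and $\eta=3\sqrt\eps$.

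Fix $\delta$ so small that $C\eta B^{N-1}\le\alpha/4$ for these values. Gronwall's inequality then gives $\cD\le C'\tau^{1-\alpha/2}$, with $C'$ independent of $k$ for large $k$. Therefore
$$\int_{|u^k|\le k}|u^k-v|^{N+2}\,dx\les C'\tau^{-\alpha/2}.$$
By Fatou's lemma, the same bound holds for $\int|u-v|^{N+2}\,dx$. Finally,
$$\big\|t^\alpha(u-v)(t,t\,\cdot)\big\|_{L^{N+2}}^{N+2}=t^{-2\sigma}\int|u-v|^{N+2}\,dx\to0.$$
Together with \eqref{vconv}, this proves the theorem.
\end{proof}

\begin{thebibliography}{SWZ2}
\bibitem[BeSo]{BeSo} M. Beceanu, A. Soffer, \emph{Large outgoing solutions to supercritical wave equations}, Int. Math. Res. Not. (2018).
\bibitem[BuCh]{BuCh} T. Buckmaster, J. Chen, \emph{Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$}, arXiv:2410.15619.
\bibitem[CIP]{CIP} M. Cadiot, A. D. Ionescu, S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.
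\bibitem[ChGa]{ChGa} J.-Y. Chemin, I. Gallagher, \emph{Large, global solutions to the Navier--Stokes equations, slowly varying in one direction}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem[DWZ]{DWZ} S. Dong, Z. Wyatt, J. Zhao, \emph{Global dynamics of a supercritical wave equation in a large data regime}, arXiv:2605.15662.
\bibitem[JiSv]{JiSv} H. Jia, V. \v Sver\'ak, \emph{Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions}, Invent. Math. 196 (2014).
\bibitem[J\"or]{Jor} K. J\"orgens, \emph{Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. 77 (1961).
\bibitem[KaWe]{KaWe} O. Kavian, F. Weissler, \emph{Finite energy self-similar solutions of a nonlinear wave equation}, Comm. Partial Differential Equations 15 (1990).
\bibitem[KeMe]{KeMe} C. Kenig, F. Merle, \emph{Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications}, Amer. J. Math. 133 (2011).
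\bibitem[KiVi]{KiVi} R. Killip, M. Visan, \emph{The defocusing energy-supercritical nonlinear wave equation in three space dimensions}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem[KrSc]{KrSc} J. Krieger, W. Schlag, \emph{Large global solutions for energy supercritical nonlinear wave equations on $\R^{3+1}$}, arXiv:1403.2913.
\bibitem[LOY]{LOY} J. Luk, S.-J. Oh, S. Yang, \emph{Solutions to the Einstein-scalar-field system in spherical symmetry with large bounded variation norms}, arXiv:1605.03893.
\bibitem[Pec]{Pec} H. Pecher, \emph{Self-similar and asymptotically self-similar solutions of nonlinear wave equations}, Math. Ann. 316 (2000).
\bibitem[Pla]{Pla} F. Planchon, \emph{Self-similar solutions and semi-linear wave equations in Besov spaces}, J. Math. Pures Appl. 79 (2000).
\bibitem[RiYo]{RiYo} F. Ribaud, A. Youssfi, \emph{Global solutions and self-similar solutions of semilinear wave equation}, Math. Z. 239 (2002).
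\bibitem[Seg]{Seg} I. E. Segal, \emph{The global Cauchy problem for a relativistic scalar field with power interaction}, Bull. Soc. Math. France 91 (1963).
\bibitem[SWZ1]{SWZ1} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.
\bibitem[SWZ2]{SWZ2} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.
\bibitem[Sog]{Sog} C. Sogge, \emph{Lectures on Non-Linear Wave Equations}, 2nd ed., International Press, 2008.
\bibitem[Sts]{Sts} W. Strauss, \emph{On weak solutions of semi-linear hyperbolic equations}, An. Acad. Brasil. Ci. 42 (1970).
\bibitem[Str]{Str} M. Struwe, \emph{On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations}, Int. Math. Res. Not. (2006).
\bibitem[Tao]{Tao} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016).
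\end{thebibliography}

\end{document}
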